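\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newtheorem{thma}{Theorem}\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}\newtheorem{rem}[prop]{Remark}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\R{\mathbb R}
\def\wa{{\mathbf a}}\def\wb{{\mathbf b}}\def\eps{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{\bf A blender mechanism at a parabolic point and the Newhouse phenomenon for conservative holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
Newhouse domains are open sets of parameters in which tangencies between stable and unstable manifolds cannot be removed. We prove that they appear in every holomorphic one-parameter family of volume-preserving maps of a complex surface that unfolds a quadratic homoclinic tangency. In particular, the bifurcation locus of the area-preserving complex H\'enon family $(x,y)\mapsto(x^2+c-y,x)$ has non-empty interior. The hyperbolic sets responsible for this exist, without perturbation, near the parabolic fixed point at $c=1$. Returns to this point are indexed by the periods of an elliptic curve, and the density of the directions of primitive periods yields a covering property of blender type.

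\tableofcontents

\section{Introduction}

A homoclinic tangency is a non-transverse intersection between the stable and unstable manifolds of a saddle periodic point. A single tangency can be removed by a small perturbation. Newhouse \cite{N} proved that, for dissipative diffeomorphisms of a real surface, its unfolding nevertheless creates open sets of maps in which a hyperbolic set has tangencies. The area-preserving case required a different proof, due to Duarte \cite{Du08}. Both proofs end by intersecting two thick Cantor sets on a line.

For holomorphic maps the Cantor sets lie in a plane. Buzzard \cite{Bu} constructed robust tangencies for polynomial automorphisms of $\C^2$ of high degree, and further intersection criteria were given in \cite{Bi,AM}. The complex Newhouse problem asks whether \emph{every} unfolding of a quadratic tangency creates robust ones. Avila, Lyubich and Zhang have announced a positive answer for dissipative maps (see the introduction of \cite{Duj}). Together with the results of Dujardin and Lyubich \cite{DL} and Dujardin \cite{Duj}, this shows that the bifurcation locus of a moderately dissipative H\'enon family is the closure of its interior.

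These results leave out conservative families. There the rescaled return maps do not degenerate to one-dimensional maps, so the large hyperbolic sets of quadratic polynomials \cite{Sh} are not available. Duarte's Cantor sets lie on a real line, and an imaginary translation separates them. The other approach in \cite{Duj} needs the ratio of the two Lyapunov exponents of a saddle to vary, whereas here it equals $-1$. To our knowledge, it was not even known whether stable maps are dense in the quadratic area-preserving family
\begin{equation}\label{eq:henon}
f_c(x,y)=(x^2+c-y,\,x),\qquad c\in\C .
\end{equation}

In this paper we solve the conservative case of the problem. The guiding idea comes from Li's work \cite{Li} on heterodimensional cycles, which continues that of Li and Turaev \cite{LT}. They consider at once the infinitely many first return maps near a degenerate invariant set. These maps are nearly affine in a cross-form, and an arithmetic condition makes their positions dense. Finitely many of them then have a covering property, which produces a blender in the sense of \cite{BD} without any perturbation. We carry out this scheme near a parabolic fixed point, with a lattice of periods in the role of the moduli of the cycle.

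\subsection{Newhouse domains in conservative families}

A \emph{holomorphic family} consists of injective holomorphic maps $g_\mu$ from an open subset of a complex surface into that surface, depending holomorphically on one complex parameter $\mu$. It is \emph{conservative} if $g_\mu^*\Omega_\mu=b\,\Omega_\mu$ for a constant $b$ with $|b|=1$ and nowhere vanishing holomorphic $2$-forms $\Omega_\mu$ depending holomorphically on $\mu$.

Let a saddle periodic point $P$ have a quadratic tangency between $W^u(P)$ and $W^s(P)$. A local equation of $W^s(P)$, restricted to $W^u(P)$, has a non-degenerate critical point at the tangency. The critical value is a holomorphic function of $\mu$. The tangency is \emph{non-persistent} if this function is not identically zero.

\begin{defi}[Newhouse domains]
A non-empty open set $\mathcal N$ of parameters is a \emph{Newhouse domain} if there are a transitive hyperbolic set $\Lambda_\mu$ and a periodic point $O_\mu\in\Lambda_\mu$, varying continuously with $\mu\in\mathcal N$, such that
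\begin{itemize}
\item for every $\mu\in\mathcal N$, a leaf of $W^u(\Lambda_\mu)$ is tangent to a leaf of $W^s(\Lambda_\mu)$, and this remains true for all holomorphic maps close to $g_\mu$;
\item the parameters at which $O_\mu$ has a non-persistent quadratic homoclinic tangency are dense in $\mathcal N$.
\end{itemize}
\end{defi}

\begin{thma}\label{thm:A}
Let a conservative holomorphic family have a non-persistent quadratic homoclinic tangency at $\mu_0$. Then every neighborhood of $\mu_0$ contains a Newhouse domain.
\end{thma}

There is no condition on the multipliers or on the speed of the unfolding. The proof is local, so the surface may also vary holomorphically with $\mu$, as it does in families of automorphisms of K3 surfaces. The set $\Lambda_\mu$ is born near the orbit of tangency; we do not claim that it contains the continuation of $P$.

Dujardin's first main theorem in \cite{Duj} concerns holomorphic families in domains of $\C^2$. It states that a non-persistent homoclinic tangency of any order is accumulated by non-persistent quadratic ones, provided that the multipliers $\gamma,\lambda$ satisfy no persistent relation $\gamma^i\lambda^j=1$ with $i,j\ge1$. In a conservative family such a relation forces $i=j$, so $b$ is a root of unity. Hence we obtain

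\begin{cor}
For families in domains of $\C^2$ with $b$ not a root of unity, Theorem \ref{thm:A} holds for non-persistent tangencies of every order.
\end{cor}

\subsection{Hyperbolic sets near a parabolic point}

The map $f_1$ has the fixed point $(1,1)$, with both multipliers equal to $1$. Theorem \ref{thm:A} rests on the following property of this single map.

\begin{thma}\label{thm:B}
Every closed ball $\mathbb B$ centered at $(1,1)$ contains a non-trivial transitive hyperbolic set $\Lambda$ of $f_1$, with a periodic point $O$, that has the following property. There is a neighborhood $\mathcal V$ of $f_1$, for the uniform norm on $\mathbb B$, such that in any holomorphic family of maps from $\mathcal V$, every non-persistent quadratic homoclinic tangency of the continuation of $O$ is accumulated by Newhouse domains associated with the continuation of $\Lambda$.
\end{thma}

The maps in Theorem \ref{thm:B} need not be conservative, and the orbit of tangency may leave $\mathbb B$.

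\subsection{The interior of the bifurcation locus}

The \emph{bifurcation locus} of a family is the closure of the set of parameters at which some periodic point has a non-constant multiplier of modulus one (cf.\ \cite{DL}).

\begin{cor}\label{cor:bif}
In a conservative holomorphic family, every parameter with a non-persistent quadratic homoclinic tangency lies in the closure of the interior of the bifurcation locus. For the family \eqref{eq:henon}, this interior is non-empty and accumulates on $c=1$.
\end{cor}

\subsection{Plan of the proofs}

In Section \ref{sec:return} we compute the first return maps near $(1,1)$. An orbit follows a level curve of an approximate first integral, which is an elliptic curve. It jumps to another level when it passes close to a pole of the Weierstrass function. This is a complex version of the separatrix map \cite{Ch}. The jump is caused by the splitting of two parabolic curves, which was analyzed in depth by Gelfreich and Sauzin \cite{GS}. We prove directly the little that we need about it.

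In Section \ref{sec:blender} we construct $\Lambda$, in the manner of the anti-integrable limit \cite{AA}, and prove the covering property. In Section \ref{sec:robust} we apply it alternately in forward and backward time and obtain Theorem \ref{thm:B}. This alternation follows Newhouse's gap lemma and the recurrence criterion of Moreira and Yoccoz \cite{MY}. In Section \ref{sec:unfold} we deduce Theorem \ref{thm:A} and Corollary \ref{cor:bif}, using a rescaling lemma proved in the appendix.

\section{First return maps}\label{sec:return}

\subsection{Weierstrass coordinates}

In the coordinates $u=(x-1)/6$, $v=(x-y)/6$ we have $f_1(u,v)=(u+v+6u^2,\,v+6u^2)$. Put $Z=v\,\partial_u+6u^2\partial_v$.

\begin{lem}\label{lem:normal}
After a holomorphic change of coordinates at the origin, $f_1$ differs by $O(\|(u,v)\|^{10})$ from the time-one map of $aZ$, where $a$ is holomorphic and $a(0)=1$.
\end{lem}

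\begin{proof}
The germ $f_1$ is unipotent and preserves area, so its formal logarithm is a Hamiltonian vector field. Give $u,v$ the weights $2,3$. The part of lowest weight of the logarithm is $Z$, so the Hamiltonian is $v^2/2-2u^3$ plus terms of weight greater than $6$. Truncate it at a high order. The truncation has a singularity of type $A_2$, hence equals $v^2/2-2u^3$ in suitable holomorphic coordinates \cite{AGV}. In these coordinates its Hamiltonian field is $aZ$ with $a(0)\neq0$. A dilation $(u,v)\mapsto(q^2u,q^3v)$ makes $a(0)=1$.
\end{proof}

Let $\wp(s;I)$ be the Weierstrass function with $\wp'^2=4\wp^3-I$, and let $\mathcal P(s,I)=(\wp,\wp')$. Then $\partial_s\mathcal P=Z\circ\mathcal P$, the Jacobian of $\mathcal P$ equals $-1/2$, and
$$\wp(qs;q^{-6}I)=q^{-2}\wp(s;I),\qquad \wp(s;0)=s^{-2}.$$
For $I\ne0$ the poles are the periods. They form the lattice $I^{-1/6}\mathcal L$, where
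$$\mathcal L=\omega_1(\Z+e^{i\pi/3}\Z),\qquad\omega_1>0 .$$
Let $d=d(s,I)$ be the distance from $s$ to the nearest pole.

\begin{lem}\label{lem:lift}
In the region where $d$ is large there is a holomorphic map $F$ with $\mathcal P\circ F=f_1\circ\mathcal P$ and
\begin{equation}\label{eq:F}
F(s,I)=(s+1+\phi_1,\ I+\phi_2),\qquad \phi_1=O(d^{-2}),\quad\phi_2=O(d^{-20}).
\end{equation}
\end{lem}

\begin{proof}
Note that $|I|=O(d^{-6})$. Periodicity and homogeneity therefore reduce estimates on $\mathcal P$ to the compact set $\{|s|=d=1\}$, near which $\mathcal P$ is a local biholomorphism. It follows that $\mathcal P=O(d^{-2})$ and that $\mathcal P$ is injective on a bidisc about $(s,I)$ with radii comparable to $d$ and $d^{-6}$. Moreover, moving the image by $O(d^{-20})$ moves $s$ by $O(d^{-16})$ and $I$ by $O(d^{-23})$. The flow of $aZ$ lifts to $\dot s=1+O(d^{-2})$, $\dot I=0$. Now apply Lemma \ref{lem:normal}.
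\end{proof}

\subsection{Splitting of the parabolic curves}

Where $|s|$ is large and $|Is^6|$ is small, we have $d=|s|$. Cauchy's estimates give there
\begin{equation}\label{eq:dphi}
\partial_s\phi_1=O(s^{-3}),\quad\partial_I\phi_1=O(s^{4}),\quad
\partial_s\phi_2=O(s^{-21}),\quad\partial_I\phi_2=O(s^{-14}).
\end{equation}
Write $\phi=(\phi_1,\phi_2)$. On the sectors $|\arg(\pm t-R)|<3\pi/4$, with $R$ large, consider the equations
$$\Gamma^+(t)=(t,0)-\sum_{j\ge0}\phi(\Gamma^+(t+j)),\qquad
\Gamma^-(t)=(t,0)+\sum_{j\ge1}\phi(\Gamma^-(t-j)).$$
By \eqref{eq:F} and \eqref{eq:dphi}, the right-hand sides are contractions on the set of holomorphic maps $(t+\zeta_1,\zeta_2)$ with $\sup\max(|\zeta_1|,|t^7\zeta_2|)\le1$. The solutions satisfy
$$F(\Gamma^\pm(t))=\Gamma^\pm(t+1),\qquad\Gamma^\pm(t)=(t+O(t^{-1}),\,O(t^{-19})).$$
For large $|s|$ with $|\arg(\pm s)|\le2\pi/3$, these curves are graphs $I=\chi^\pm(s)=O(s^{-19})$. Put $I^\pm=I-\chi^\pm(s)$. The function $I^\pm\circ F$ vanishes where $I^\pm$ does, and its $I$-derivative is $1+O(s^{-14})$ by \eqref{eq:dphi}. Hence
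\begin{equation}\label{eq:Ipm}
I^\pm\circ F=I^\pm\cdot(1+O(s^{-14})).
\end{equation}

\begin{lem}\label{lem:split}
There are an integer $k\ge1$ and a constant $C_0\neq0$ such that
$$\chi^-(s)-\chi^+(s)=C_0e^{2\pi iks}(1+o(1))$$
as $\Im s\to+\infty$ with $\Re s$ bounded.
\end{lem}

\begin{proof}
Let $\theta(t)=I^+(\Gamma^-(t))$. By \eqref{eq:Ipm}, in a sector around the positive imaginary axis we have $\theta(t+1)=e^{\ell(t)}\theta(t)$, with $\ell=O(t^{-14})$ holomorphic. For a large $R'$ and $0<\Re t<1$, put
$$L(t)=\int_{iR'}^{i\infty}\frac{\ell(\tau)\,d\tau}{e^{2\pi i(\tau-t)}-1}.$$
Bending the ray of integration continues $L$ across the sides of the strip, and the residue theorem gives $L(t+1)-L(t)=\ell(t)$. By dominated convergence, $L\to0$ as $\Im t\to+\infty$ with $\Re t$ bounded. Thus $\theta e^{-L}$ is $1$-periodic and tends to zero. If $\theta\not\equiv0$, the first non-zero Fourier term gives the lemma.

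We exclude $\theta\equiv0$ by an argument in the spirit of \cite{U}. The maps $\psi^\pm=\mathcal P\circ\Gamma^\pm$, read in the original coordinates, extend to entire curves through the relation $f_1\psi^\pm(t)=\psi^\pm(t+1)$. Along $\mathcal P\circ\Gamma^+$ we have $-2u/v=t+O(t^{-1})$. So $\psi^+$ is injective on a right half-plane, and hence on $\C$.

If $\theta\equiv0$, the analytic set $\{\psi^-(t)=\psi^+(t')\}\subset\C^2$ has an irreducible component of dimension one. It projects injectively to the $t$-axis, so it is the graph of a holomorphic function $t'(t)$ on a domain $\mathcal D$. The graph is closed, so $t'(t)\to\infty$ at each finite boundary point of $\mathcal D$. By Rad\'o's theorem, applied to $1/t'$, these boundary points are isolated. Hence $\mathcal D$ is dense in $\C$. The points of $\psi^-(\mathcal D)$ have bounded full orbits, and such points form a compact set for a H\'enon map. Therefore the non-constant entire map $\psi^-$ is bounded, a contradiction.
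\end{proof}

\subsection{The cross-form}

From now on $E(t)=e^{2\pi ikt}$ and $r=10^{-3}$. Let $\mathcal W$ be a finite set of primitive vectors $\omega\in\mathcal L$ with $|\arg\omega|<\pi/6$, to be chosen in Section \ref{sec:blender}. Let $T>0$ be large. \emph{Every $o(1)$ in Sections \ref{sec:return}--\ref{sec:robust} from here on refers to $T\to\infty$ with $\mathcal W$ fixed.} A \emph{symbol} is a pair $\sigma=(n,\omega)\in\mathbb N\times\mathcal W$ whose \emph{level}
$$J_\sigma=(T\omega/n)^6$$
satisfies $|J_\sigma-1|<r$. In particular, $n$ is comparable to $T$. Sixth roots are principal ones.

Choose $s_T$ with $|\Re s_T|\le1$ and $C_0E(s_T)=T^{-6}$. Then $\Im s_T$ is comparable to $\ln T$. Put $m=\lfloor\sqrt T\rfloor$ and
$$\Phi(t,J)=\mathcal P(s_T-m+t,\ T^{-6}J).$$
On any fixed bidisc, $\Phi$ is an embedding for large $T$.

\begin{prop}\label{prop:cross}
There are holomorphic functions $K(t,J)$, $U_\sigma(t,\bar t)$ and $V_\sigma(t,\bar t)$, with $K$ independent of the symbol $\sigma=(n,\omega)$, such that $f_1^n$ takes $\Phi(t,U_\sigma(t,\bar t))$ to $\Phi(\bar t,V_\sigma(t,\bar t))$ and
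\begin{gather}
K(t,J)=J+E(t)+o(1),\label{eq:K}\\
K(t,U_\sigma(t,\bar t))=\Big(\frac{T\omega}{n+t-\bar t}\Big)^6+o(T^{-1}),\qquad
V_\sigma(t,\bar t)=\Big(\frac{T\omega}{n+t-\bar t}\Big)^6+o(T^{-1}).\label{eq:cross}
\end{gather}
The estimates are uniform in $\sigma$ and on any fixed bounded set of $t,\bar t,J$. These orbit segments stay within $o(1)$ of the fixed point.
\end{prop}

Here and below a bar marks an image point, not complex conjugation.

\begin{proof}
Iterate $(s_T-m+t,T^{-6}J)$ by $F$.

\emph{Passage near the pole.} Since $m^{-19}=O(T^{-9})$, initially $I^-=T^{-6}(J+o(1))$. During the first $2m$ steps, $s$ moves along a nearly horizontal line at height $\Im s_T+O(1)$, so $\sum|s|^{-2}=o(1)$. By \eqref{eq:F} and \eqref{eq:Ipm}, after $m$ steps we have $s=s_T+t+o(1)$ and $I^-=T^{-6}(J+o(1))$. At this moment Lemma \ref{lem:split} gives
$$I^+=I^-+\chi^--\chi^+=T^{-6}(J+E(t)+o(1)).$$
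We then use \eqref{eq:Ipm} for $I^+$ during $m$ more steps. The estimates remain applicable by induction, because $|Is^6|=O(T^{-3})+O(|s|^{-13})$ throughout. The orbit arrives at $(s_T+m+t+o(1),\,T^{-6}K)$. This defines $K$ and proves \eqref{eq:K}.

\emph{Flight to the next pole.} Suppose that $|K-1|<1/2$ and that $t^*=t+n-T\omega K^{-1/6}$ is bounded. The period $T\omega K^{-1/6}$ then equals $n+O(1)$. During the remaining $n-2m$ steps, $s$ stays within $O(\ln T)$ of the segment from $0$ to this period, and at distance at least $m/2$ from its ends. Since $\omega$ is primitive, all other poles are at distance at least $\mathrm{const}\cdot T$ from the segment. Hence $\sum d^{-2}=O(m^{-1})$ and $\sum d^{-20}=O(T^{-9})$. By \eqref{eq:F}, $T^6I$ changes by $O(T^{-3})$. The relevant poles thus move by $o(1)$, which justifies the description of the orbit by induction. Subtracting the period at the end, we get
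$$f_1^n\Phi(t,J)=\Phi(t^*+o(1),\ K+O(T^{-3})).$$

By \eqref{eq:K}, the equation $K(t,J)=(T\omega/(n+t-t^*))^6$ defines $J$ as a holomorphic function of $(t,t^*)$. By Rouch\'e's theorem, $\bar t=t^*+o(1)$ can be solved for $t^*$. This gives \eqref{eq:cross}.
\end{proof}

Since the estimates hold on every fixed bounded set, we may differentiate them. Writing $\partial_1,\partial_2$ for the partial derivatives, we obtain
\begin{equation}\label{eq:UV}
\begin{aligned}
U_\sigma&=J_\sigma-E(t)+o(1),&\quad \partial_2U_\sigma&=(6J_\sigma/n)(1+o(1)),\\
V_\sigma&=J_\sigma+o(1),& \partial_1V_\sigma&=-(6J_\sigma/n)(1+o(1)).
\end{aligned}
\end{equation}

For each $T$ there are finitely many symbols. So there is a neighborhood $\mathcal V$ of $f_1$, depending on $T$, such that Proposition \ref{prop:cross} and \eqref{eq:UV} hold for all $g\in\mathcal V$, on the bounded sets used below, with the same $\Phi$ and $K$. The functions $U_\sigma,V_\sigma$ depend holomorphically on $g$. All estimates in the next section are uniform in $g\in\mathcal V$.

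\section{A blender mechanism near the parabolic point}\label{sec:blender}

\subsection{Choice of the periods}

Put $\delta=e^{-19}r$ and $\eps=e^{-18}\delta/20$. For $\kappa\neq0$, let $\angle\kappa$ be the distance from $\arg\kappa$ to $\frac\pi2\Z$. A \emph{test segment} is a segment in $\C$ of length $r/(\pi k)$ whose direction $\kappa$ and midpoint $z_*$ satisfy
$$\angle\kappa\ge\pi/8,\qquad|z_*|\le30,\qquad e^{-17}\delta\le|E(z_*)|\le e^{17}\delta .$$
On such a segment, $|\log(E(z)/E(z_*))|\le r$, and therefore $20\eps\le|E(z)|\le r/2$.

The function $E$ maps a test segment to an arc of a logarithmic spiral, which is not contained in a line. So, for $|J-1|\le r$, the values of $\arg(J\pm E(z))$ on the segment fill a non-degenerate subinterval of $(-2r,2r)$. By compactness, its length is at least some $\nu>0$ that depends only on $k$.

For a prime $p$, put $N=p\omega_1$ and
$$\mathcal W=\{\omega_1(p+je^{i\pi/3}):\ j\in\Z,\ 0<|j|<rp\}.$$
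These vectors are primitive because $p$ is prime, and they satisfy $|\omega/N-1|<r$. The numbers $6\arg\omega$ have gaps $O(1/p)$ and, for large $p$, reach beyond $\pm2r$. We fix $p$ so large that
\begin{equation}\label{eq:dense}
\text{every subinterval of $(-2r,2r)$ of length $\min(\nu/3,r/10)$ contains some $6\arg\omega$, $\omega\in\mathcal W$.}
\end{equation}
This is our counterpart of the density of the constant terms of the return maps in \cite{Li}.

\subsection{The hyperbolic set}

A \emph{link} from a symbol $\sigma$ to a symbol $\sigma'$ is a number $\tau$ with $|\tau|\le40$ and $E(\tau)=J_{\sigma'}-J_\sigma$. A \emph{word} is a sequence $\wa=\sigma_0\tau_1\sigma_1\dots\tau_l\sigma_l$ of symbols joined by links. Let $D=\{|t|<41\}$.

Two consecutive returns fit together when $V_\sigma(t^-,t)=U_{\sigma'}(t,t^+)$. By \eqref{eq:UV}, this equation reads $E(t)=E(\tau)+o(1)$. It has a unique solution $t=\varphi(t^-,t^+)=\tau+o(1)$ near $\tau$, and
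\begin{equation}\label{eq:link}
\partial_1\varphi=\frac{6J_\sigma}{nE'(\tau)}(1+o(1)),\qquad
\partial_2\varphi=\frac{6J_{\sigma'}}{n'E'(\tau)}(1+o(1)).
\end{equation}
Both derivatives are comparable to $1/T$.

Given a word $\wa$ and $t_0,t_{l+1}\in D$, the system $t_j=\varphi_j(t_{j-1},t_{j+1})$, $1\le j\le l$, is a contraction. Its solution is an orbit segment from $\Phi(t_0,U_\wa)$ to $\Phi(t_{l+1},V_\wa)$, where
$$U_\wa(t_0,t_{l+1})=U_{\sigma_0}(t_0,t_1),\qquad V_\wa(t_0,t_{l+1})=V_{\sigma_l}(t_l,t_{l+1}).$$
Differentiating the system gives, for a constant $C$,
\begin{equation}\label{eq:decay}
|\partial t_j/\partial t_0|\le(C/T)^j,\qquad|\partial t_j/\partial t_{l+1}|\le(C/T)^{l+1-j}.
\end{equation}
Put $A_\wa=\partial_2U_\wa(0,0)$ and $B_\wa=\partial_1V_\wa(0,0)$.

\begin{lem}\label{lem:dist}
The numbers $A_\wa,B_\wa$ are non-zero. On $D^2$ we have $\partial_2U_\wa=A_\wa(1+o(1))$ and $\partial_1V_\wa=B_\wa(1+o(1))$, uniformly over all words.
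\end{lem}

\begin{proof}
Let $\hat\wa=\wa\tau\sigma$, where $\wa$ has $l$ links. Let $\zeta(t_0,\bar z)$ be the coordinate $t_{l+1}$ of the orbit of $\hat\wa$ with ends $t_0,\bar z$. Then
\begin{equation}\label{eq:comp}
U_{\hat\wa}(t_0,\bar z)=U_\wa(t_0,\zeta(t_0,\bar z)),\qquad
\partial_2\zeta=\frac{6J_\sigma}{nE'(\tau)}(1+o(1)),\qquad|\partial_1\zeta|\le(C/T)^{l+1},
\end{equation}
by \eqref{eq:link} and \eqref{eq:decay}. By Cauchy's estimates, both derivatives of $\log\partial_2\zeta$ are $o(1)$, and the first is also $O((C/T)^l)$. Let $x_l$ and $y_l$ be the suprema of $|\partial_1\log\partial_2U_\wa|$ and $|\partial_2\log\partial_2U_\wa|$ over words with $l$ links. Then $x_0,y_0=o(1)$ and
$$y_{l+1}\le\frac CT\,y_l+o(1),\qquad x_{l+1}\le x_l+(C/T)^{l+1}y_l+\min\{o(1),O((C/T)^l)\}.$$
Hence $x_l,y_l=o(1)$ uniformly in $l$. For $V_\wa$, add symbols on the left instead.
\end{proof}

Each bi-infinite word determines an orbit in the same way. Let $\Lambda$ be the union of these orbits. It is compact, and it lies in $\mathbb B$ for large $T$. By \eqref{eq:link}, tangent vectors along it satisfy $|dt_j|\le(C/T)(|dt_{j-1}|+|dt_{j+1}|)$. So the cones $|dt_{j+1}|\ge|dt_j|$ are forward invariant and expanded, and the opposite cones are backward invariant and expanded. Thus $\Lambda$ is hyperbolic.

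For a right-infinite word $\wa$, the functions $U$ of its initial parts converge exponentially fast to a function $U_\wa(t_0)$. Its graph, in the chart $\Phi$, lies in a stable leaf of $\Lambda$. Similarly, a left-infinite word $\wb$ gives a graph $J=V_\wb(t)$ in an unstable leaf.

Two symbols whose levels differ by at least $r/4$ are linked. By \eqref{eq:dense}, for some $\omega$ the levels of the symbols $(n,\omega)$ fill, with gaps $O(1/T)$, a chord of $\{|J-1|<r\}$ of length greater than $3r/2$. Hence any two symbols can be joined both through some $(n,\omega)$ and through $(n+1,\omega)$. It follows that $\Lambda$ is transitive and non-trivial.

Fix a periodic word and the corresponding periodic point $O$ in the chart $\Phi$. By the preceding paragraph, any finite word can be joined to the word of $O$, and the total time can be given any residue modulo the period. Therefore
\begin{equation}\label{eq:mix}
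\text{every word has extensions whose graphs lie in $W^s(O)$ and in $W^u(O)$.}
\end{equation}

\subsection{Marks}

We now describe where the orbit of a word can be continued. Let $J_\wa$ be the level of the last symbol of $\wa$, and let $J^\wb$ be the level of the first symbol of $\wb$. For $\omega\in\mathcal W$ define
$$\Xi^+(z)=z-T\omega\,K(z,V_\wa(0,z))^{-1/6},\qquad
\Xi^-(z)=z+T\omega\,U_\wb(z,0)^{-1/6}.$$
The quantities raised to the power $-1/6$ equal $J_\wa+E(z)+o(1)$ and $J^\wb-E(z)+o(1)$, respectively. We use these functions only where those quantities are close to $1$.

\begin{defi}[Marks]
A \emph{right mark} of $\wa$ is a point $z$, together with a vector $\omega\in\mathcal W$, such that
$$|z|<39,\qquad|J_\wa+E(z)-1|<r-\eps,\qquad\Xi^+(z)\in\R .$$
It is \emph{deep} if the inequalities hold with $38$ and $r-2\eps$. Its \emph{multiplier} is $M(z)=(\Xi^+)'(z)$. \emph{Left marks} of $\wb$ are defined in the same way, using $J^\wb-E(z)$ and $\Xi^-$.
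\end{defi}

For both kinds of marks, differentiation gives
\begin{equation}\label{eq:M}
M(z)=\tfrac16T\omega J^{-7/6}E'(z)(1+o(1))=iQE(z)e^{\vartheta},\qquad Q=\pi kNT/3,\quad|\vartheta|<3r,
\end{equation}
where $J$ stands for $J_\wa+E(z)$ or $J^\wb-E(z)$. We state the next three results for right marks. They hold for left marks, with the same proofs, after interchanging $U$ with $V$ and $A$ with $B$.

\begin{lem}\label{lem:extend}
Let $z$ be a right mark of a word $\wa$ with at least one link. There are a word $\hat\wa=\wa\tau\sigma$ and a point $\bar z$ with $|\bar z|\le1$ such that
$$A_{\hat\wa}=\frac{A_\wa}{M(z)}(1+o(1)),\qquad
\sup_{t\in D}|U_{\hat\wa}(t,\bar z)-U_\wa(t,z)|=o(1)\,|A_{\hat\wa}| .$$
\end{lem}

\begin{proof}
Since $\Xi^+(z)$ is real, there is an integer $n$ such that $z^*=\Xi^+(z)+n$ satisfies $|z^*|\le1/2$. Then
$$K(z,V_\wa(0,z))=\big(T\omega/(n+z-z^*)\big)^6 .$$
Thus $\sigma=(n,\omega)$ is a symbol of level $J_\wa+E(z)+o(1)$, and there is a link $\tau=z+o(1)$ to it. By \eqref{eq:cross} and Rouch\'e's theorem, there is $\bar z=z^*+o(1)$ with $U_\sigma(z,\bar z)=V_\wa(0,z)$. In the notation of \eqref{eq:comp}, this means that $\zeta(0,\bar z)=z$.

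Since $n=T\omega J_\sigma^{-1/6}$, the first claim follows from \eqref{eq:comp}, \eqref{eq:M} and Lemma \ref{lem:dist}. The second follows from $|\zeta(t,\bar z)-z|=O(T^{-2})$.
\end{proof}

\begin{lem}\label{lem:test}
There is $\eta>0$ such that the following holds for large $T$ and every word $\wa$. Let $z_*$ be the midpoint of a test segment. Assume that the angle between $E(z_*)$ and $1-J_\wa$ is at most $\pi/4$, or that $J_\wa=1$. Then every continuous path uniformly $\eta$-close to the segment contains a deep right mark $z$ of $\wa$, and
$$M(z)=iQE(z_*)e^{\vartheta},\qquad|\vartheta|<5r .$$
\end{lem}

For left marks, $-E(z_*)$ replaces $E(z_*)$ in the angle condition.

\begin{proof}
On the segment, $w=E(z)$ makes an angle of at most $\pi/3$ with $1-J_\wa$, and $20\eps\le|w|\le r/2$. With $\rho=|J_\wa-1|<r$, convexity in $\rho$ gives
$$|J_\wa+w-1|^2\le\rho^2-\rho|w|+|w|^2\le r^2-r|w|/2\le(r-5\eps)^2 .$$
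So the inequalities required of a deep mark hold along the whole path, with a margin.

By \eqref{eq:dense}, some $6\arg\omega$ lies in the middle third of the interval of values of $\arg(J_\wa+E(z))$ on the segment. For small $\eta$ and large $T$, the imaginary part of $\omega K(z,V_\wa(0,z))^{-1/6}$ therefore takes values of both signs on the path, bounded away from zero. Hence $\Im\Xi^+$ changes sign, and it vanishes at some point of the path. The formula for $M(z)$ follows from \eqref{eq:M}.
\end{proof}

\subsection{The covering property}

Put $h=(Q\delta)^{-1/2}$, which is comparable to $T^{-1/2}$. Define
$$\mathcal R=\{\kappa:\ |\ln|\kappa/h||<9,\ \angle\kappa>\pi/8\},\qquad
\mathcal R_0=\{\kappa:\ |\ln|\kappa/h||\le8.5,\ \angle\kappa\ge\pi/5\}.$$
Note that $\kappa e^{o(1)}\in\mathcal R$ whenever $\kappa\in\mathcal R_0$.

\begin{prop}\label{prop:cover}
Let $\wa$ be a word, $\kappa\in\mathcal R$ and $|z_0|\le2$. Let $z(x)$ be a continuous path, defined for real $x$ with $|\kappa x|\le35$, that is $\eta$-close to $z_0-\kappa x$. Then some $z(x)$ is a deep right mark of $\wa$ with
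$$\frac1{\kappa M(z(x))}\in\mathcal R_0 .$$
\end{prop}

\begin{proof}
There are four numbers $\xi$ with $|\xi|=\delta h/|\kappa|$ and $\angle(\kappa\xi)=\pi/4$. Choose one that makes an angle of at most $\pi/4$ with $1-J_\wa$.

Along the line $z_0-\kappa\R$, while $\arg E$ makes one full turn, $\ln|E|$ changes by a non-zero amount of at most $2\pi\tan(3\pi/8)<16$. So the line contains a point $z_*$ with $E(z_*)/\xi\in[e^{-8},e^8]$. Then $e^{-17}\delta\le|E(z_*)|\le e^{17}\delta$. This gives $|\Im z_*|<7$ and $|z_*-z_0|<9/\sin(\pi/8)<24$. Thus $z_*$ is the midpoint of a test segment on the line, and Lemma \ref{lem:test} provides a deep mark $z(x)$.

Since $Q|\kappa\xi|=1/h$, the number $1/(\kappa M(z(x)))$ has modulus between $he^{-8-5r}$ and $he^{8+5r}$. Its argument is within $5r$ of $\pi/4$ modulo $\pi/2$.
\end{proof}

In words, every oblique curve meets an arc of marks, and the curve is again oblique in the coordinate of the next return. This is the usual mechanism of a blender. The additional control of the modulus will let us play two such mechanisms against each other.

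\section{Robust tangencies in one-parameter families: proof of Theorem \ref{thm:B}}\label{sec:robust}

Fix $T$ large. Theorem \ref{thm:B} is the case $\tilde g=g$ of the following statement, which also allows perturbations of the family.

\begin{prop}\label{prop:robust}
Let $(g_c)$ be a holomorphic family on a domain $W\supset\mathbb B$, with $g_c\in\mathcal V$. Let $O$ have a non-persistent quadratic homoclinic tangency at $c_0$, whose orbit lies in $W$. For every sufficiently small disc $D_0$ centered at $c_0$, there are a disc $D_1\subset D_0$ and $\eps_0>0$ with the following property. Let $\mathcal M$ be a connected Riemann surface, let $c:\mathcal M\to D_0$ be a holomorphic surjection, and let $(\tilde g_\mu)_{\mu\in\mathcal M}$ be a holomorphic family with $\sup_W\|\tilde g_\mu-g_{c(\mu)}\|<\eps_0$. Then $c^{-1}(D_1)$ is a Newhouse domain of $(\tilde g_\mu)$, associated with $\Lambda$ and $O$.
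\end{prop}

\subsection{The splitting functional}

Let $\wb^O$ and $\wa^O$ be the left and right halves of the periodic word of $O$. An iterate $g_{c_0}^{n_0}$, with $n_0$ a multiple of the period, maps a piece of the graph of $V_{\wb^O}$ to a curve that has a quadratic tangency with the graph of $U_{\wa^O}$. For $g$ near $g_{c_0}$, write $\Phi^{-1}g^{n_0}\Phi=(G_1,G_2)$ near this piece. For holomorphic functions $U,V$ on $D$ close to $U_{\wa^O},V_{\wb^O}$, the function
$$t\longmapsto G_2(t,V(t))-U(G_1(t,V(t)))$$
has a unique critical point $t_*$ near the tangency, and it is non-degenerate. Let $\Delta(U,V)$ be the critical value. It is holomorphic in $(U,V,g)$, and its vanishing means that the image of the graph of $V$ has a quadratic tangency with the graph of $U$. By assumption, $\Delta_O(c)=\Delta(U_{\wa^O},V_{\wb^O})$, computed for $g_c$, has an isolated zero at $c_0$.

Since $t_*$ is critical, the variation of $\Delta$ under variations $\dot U,\dot V$ is
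\begin{equation}\label{eq:var}
\dot\Delta=-\dot U(G_1)+(\partial_JG_2-U'(G_1)\,\partial_JG_1)\,\dot V(t_*).
\end{equation}
At the initial tangency, the coefficient of $\dot V$ has a value $\varkappa\ne0$. Indeed, $G_2-U\circ G_1$ is a submersion, and its derivative along the graph of $V$ vanishes there. We keep $(U,V,g)$ in a convex neighborhood in which this coefficient equals $\varkappa(1+O(1/T))$.

Call a pair of words $(\wa,\wb)$ \emph{admissible} if $\wa$ begins with the first $j$ links of $\wa^O$ and $\wb$ ends with the last $j$ links of $\wb^O$, together with the adjacent symbols. The large integer $j$ will be fixed in Section \ref{sec:initial}. For such a pair of finite words, put
$$\Delta_{\wa,\wb}(z,z')=\Delta(U_\wa(\cdot,z),V_\wb(z',\cdot)),\qquad z,z'\in D .$$
By \eqref{eq:var} and Lemma \ref{lem:dist},
\begin{equation}\label{eq:affine}
\partial_1\Delta_{\wa,\wb}=-A_\wa(1+o(1)),\qquad\partial_2\Delta_{\wa,\wb}=\varkappa B_\wb(1+o(1)).
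\end{equation}

\subsection{The inductive step}

For a right mark $z$ of $\wa$ and a left mark $z'$ of $\wb$, put
$$\alpha=-A_\wa/M(z),\qquad\beta=\varkappa B_\wb/M(z').$$
We call $(\wa,z;\wb,z')$ a \emph{right position} if
$$z'\text{ is deep},\qquad\beta/\alpha\in\mathcal R,\qquad|\Delta_{\wa,\wb}(z,z')|<|\alpha| .$$
We call it a \emph{left position} if $z$ is deep, $\alpha/\beta\in\mathcal R$ and $|\Delta_{\wa,\wb}(z,z')|<|\beta|$.

\begin{lem}\label{lem:step}
From a right position one obtains a left position by adding one symbol at the right end of $\wa$. From a left position one obtains a right position by adding one symbol at the left end of $\wb$. In both cases $\Delta_{\wa,\wb}(z,z')=0$ in the new position.
\end{lem}

\begin{proof}
The two cases are symmetric. Take a right position and let $\kappa=\beta/\alpha$. Let $\hat\wa$ and $\bar z$ be given by Lemma \ref{lem:extend}. By \eqref{eq:var} and \eqref{eq:affine},
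$$\partial_1\Delta_{\hat\wa,\wb}=\alpha(1+o(1)),\qquad
\Delta_{\hat\wa,\wb}(\bar z,z')=\Delta_{\wa,\wb}(z,z')+o(1)\,\alpha .$$

Now move $z'$ along its arc of marks. In a neighborhood of $z'$ of fixed size, the function $\Xi^-/T$ is bounded and its derivative is bounded away from zero. For real $x$ with $|\kappa x|\le35$ we have $x=O(T^{1/2})$. So the equation $\Xi^-(z'(x))=\Xi^-(z')+x$ has a continuous solution
$$z'(x)=z'+\frac{x}{M(z')}(1+o(1))=z'+o(1).$$
Since $z'$ is deep, each $z'(x)$ is a left mark of $\wb$, with multiplier $M(z')(1+o(1))$.

Put $z_0=\bar z-\Delta_{\wa,\wb}(z,z')/\alpha$, so that $|z_0|\le2$. By \eqref{eq:affine}, for $w\in D$,
$$\Delta_{\hat\wa,\wb}(w,z'(x))=\alpha\,(w-z_0+\kappa x+o(1)).$$
By Rouch\'e's theorem, this function of $w$ has a unique zero $w(x)=z_0-\kappa x+o(1)$, which is continuous in $x$. Proposition \ref{prop:cover} gives an $x$ for which $w(x)$ is a deep right mark of $\hat\wa$ and $1/(\kappa M(w(x)))\in\mathcal R_0$. For $(\hat\wa,w(x);\wb,z'(x))$, the new value of $\alpha/\beta$ is
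$$\frac{1+o(1)}{\kappa M(w(x))}\in\mathcal R .$$
So this is a left position.
\end{proof}

Repeating the step and passing to the limit, we obtain the following:
\begin{equation}\label{eq:tang}
\text{if $g$ has a position, then $\Delta(U_\wa,V_\wb)=0$ for an admissible pair of infinite words.}
\end{equation}

\subsection{The initial position}\label{sec:initial}

\begin{lem}\label{lem:initial}
For every large $j$ there is a parameter $c_j$ such that $g_{c_j}$ has a right position, and $c_j\to c_0$.
\end{lem}

\begin{proof}
Here $T$ is fixed, and the constants in $O(\cdot)$ may depend on it. We first work at $c_0$, starting with the shortest admissible pair. For this pair $\ln|\varkappa B_\wb/A_\wa|=O(j)$.

By Lemma \ref{lem:test}, every word has a deep mark at which $E$ takes any prescribed value of modulus between $e^{-17}\delta$ and $e^{17}\delta$, up to a power of $i$ and a factor close to $1$. Extend both words at such marks $z,z'$. By Lemma \ref{lem:extend}, this multiplies $|B_\wb/A_\wa|$ by $|M(z)/M(z')|(1+o(1))$. We can make this factor equal to any given number in $[e^{-17},e^{17}]$, up to a factor between $e^{-11r}$ and $e^{11r}$. So after $O(j)$ extensions we have
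$$e^{-1}h\le|\varkappa B_\wb/A_\wa|\le eh .$$
Finally, choose deep marks $z,z'$ at which $|E|$ is close to $\delta$, with arguments such that $\beta/\alpha\in\mathcal R_0$.

Keep these words and let $c$ vary in $D_0$. Continue the marks holomorphically by keeping the values $\Xi^+(z)$ and $\Xi^-(z')$ fixed. They move by $o(1)$, so they remain deep, owing to the margin in the proof of Lemma \ref{lem:test}. By \eqref{eq:decay},
$$\Delta_{\wa,\wb}(z(c),z'(c))=\Delta_O(c)+O(2^{-j})\qquad\text{on }D_0 .$$
By Rouch\'e's theorem, this function has a zero $c_j$ with $|c_j-c_0|=O(2^{-j/q})$, where $q$ is the order of the zero of $\Delta_O$.

By \eqref{eq:comp} and \eqref{eq:M}, the ratio $\beta/\alpha$ is a product of $O(j)$ holomorphic functions of $c$, each of which varies on $D_0$ by a factor close to $1$. Cauchy's estimate shows that $\log(\beta/\alpha)$ changes by $O(j2^{-j/q})$ between $c_0$ and $c_j$. Hence $\beta/\alpha\in\mathcal R$ at $c_j$ when $j$ is large.
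\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:robust}]
Choose $c'\in D_0$ with $\Delta_O(c')\neq0$. Fix $j$ so large that Lemma \ref{lem:initial} applies and that $\Delta(U_\wa,V_\wb)\neq0$ for all admissible pairs of infinite words and all maps close to $g_{c'}$.

Marks vary continuously with the map, and a position is defined by strict inequalities. So all holomorphic maps close to $g_{c_j}$ have a position. By \eqref{eq:tang}, they have a tangency between $W^u(\Lambda)$ and $W^s(\Lambda)$. Take a small disc $D_1$ about $c_j$ and a small $\eps_0$. This gives the first property of a Newhouse domain.

Let $\mu_1\in c^{-1}(D_1)$, and let $\wa,\wb$ be given by \eqref{eq:tang} for $\tilde g_{\mu_1}$. The holomorphic function $\mu\mapsto\Delta(U_\wa,V_\wb)$ on $\mathcal M$ vanishes at $\mu_1$, but not on the non-empty set $c^{-1}(c')$. By \eqref{eq:mix}, it is a uniform limit of the corresponding functions for admissible pairs whose graphs lie in $W^s(O)$ and $W^u(O)$. By Hurwitz's theorem, these functions have isolated zeros tending to $\mu_1$. Such zeros are non-persistent quadratic homoclinic tangencies of $O$.
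\end{proof}

\section{Unfolding conservative tangencies: proof of Theorem \ref{thm:A}}\label{sec:unfold}

We use two known results on the family \eqref{eq:henon}. The first is part of Duarte's theorem on Newhouse intervals near the saddle-center bifurcation; his parameter is $a=-c$.

\begin{thm*}[{\cite[Theorem A]{Du08}}]
There are real parameters $c$ arbitrarily close to $1$ at which a saddle of $f_c$ has a quadratic homoclinic tangency that unfolds generically with $c$.
\end{thm*}

\begin{thm*}[{\cite[Section 9]{BLS}}]
For any two saddle periodic points $P,P'$ of a complex H\'enon map, $W^u(P)$ and $W^s(P')$ have a transverse intersection.
\end{thm*}

\begin{lem}\label{lem:seed}
There are parameters $c_0$ arbitrarily close to $1$ at which $O$ has a non-persistent quadratic homoclinic tangency in the family \eqref{eq:henon}.
\end{lem}

\begin{proof}
Take a parameter given by Duarte's theorem, so close to $1$ that $f_c\in\mathcal V$, and let $P$ be the saddle. Its tangency is also quadratic and non-persistent in the complex family. By the second theorem and the inclination lemma, discs in $W^u(O)$ and $W^s(O)$ converge to the tangent discs of $W^u(P)$ and $W^s(P)$. They depend holomorphically on $c$, and the convergence is uniform in a complex neighborhood of the chosen parameter. So the corresponding critical values converge, and Hurwitz's theorem applies.
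\end{proof}

The next lemma is a holomorphic version of the usual conservative rescaling, see e.g.\ \cite{MR}. We prove it in Appendix \ref{sec:rescale}.

\begin{lem}\label{lem:rescale}
Let $(g_\mu)$ be as in Theorem \ref{thm:A}, let $D_0\subset\C$ be a disc, and let $W\subset\C^2$ be a ball. Along a sequence $n\to\infty$, there are domains $\mathcal M_n$ shrinking to $\mu_0$ and holomorphic surjections $c_n:\mathcal M_n\to D_0$ with the following property. In suitable charts, depending holomorphically on $\mu\in\mathcal M_n$, an iterate of $g_\mu$ is a map $\tilde g_{n,\mu}:W\to\C^2$ satisfying
$$\sup_{\mu\in\mathcal M_n}\ \sup_W\|\tilde g_{n,\mu}-f_{c_n(\mu)}\|\to0 .$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Take $c_0$ from Lemma \ref{lem:seed}, and a ball $W$ containing $\mathbb B$ and the orbit of tangency. Proposition \ref{prop:robust}, applied to $(f_c)$, gives $D_0$, $D_1$ and $\eps_0$. For large $n$, the family $(\tilde g_{n,\mu})$ of Lemma \ref{lem:rescale} satisfies its hypothesis. So $c_n^{-1}(D_1)$ is a Newhouse domain for an iterate of $g_\mu$. Replacing $\Lambda$ by its orbit, we see that it is one for $g_\mu$.
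\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bif}]
At $c=1/2$, the map $f_c$ has a fixed point with two distinct multipliers on the unit circle, and they are non-constant functions of $c$. Apply Lemma \ref{lem:rescale} with a small disc $D_0$ about $1/2$. For large $n$, the continuation of this point has a multiplier that takes values on both sides of the unit circle over the connected set $\mathcal M_n$. Hence every parameter with a non-persistent quadratic homoclinic tangency belongs to the bifurcation locus.

The locus is closed, so it contains every Newhouse domain. The first assertion now follows from Theorem \ref{thm:A}, and the second from Lemma \ref{lem:seed}.
\end{proof}

\begin{rem}
Proposition \ref{prop:robust} also applies to the family $(x,y)\mapsto(x^2+c-by,x)$ for every fixed $b$ close to $1$. So each of these one-parameter families has a Newhouse domain.
\end{rem}

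\appendix
\section{Proof of Lemma \ref{lem:rescale}}\label{sec:rescale}

Replacing $g_\mu$ by an iterate, we may assume that the saddle is fixed and that $\mu_0=0$. Its multipliers satisfy $|\gamma|>1$ and $\gamma\lambda=b$. Choose local coordinates, holomorphic in $\mu$, in which the local invariant manifolds are the axes and the dynamics on them is linear. Then
$$g_\mu(x,y)=\big(\gamma x(1+O(y)),\ \lambda y(1+O(x))\big).$$
For a small $\rho>0$ and $|x|,|y|<\rho$, there is a unique local orbit $(x_i,y_i)_{0\le i\le n}$ with $x_n=x$ and $y_0=y$. The numbers $|y_i|$ and $|x_{n-i}|$ decrease geometrically in $i$. Therefore
$$x_0=\gamma^{-n}\xi_n(x,y),\qquad y_n=\lambda^n\eta_n(x,y),$$
where $\xi_n=x(1+O(\rho))$ and $\eta_n=y(1+O(\rho))$ are holomorphic in $(x,y,\mu)$, with bounds uniform in $n$. In particular, $\partial_x\xi_n=1+O(\rho)$ for $|x|\le\rho/2$. We use $(x,y)$ as coordinates of the point $(x_0,y_0)$.

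Let $(G_1,G_2)=g_\mu^{n_0}$ be the transition along the orbit of tangency, from a point of the $x$-axis to a point of the $y$-axis, both within $\rho/2$ of the saddle. Let $x^-(\mu)$ be the critical point of $G_1(\cdot,0)$, let $v(\mu)$ be the critical value, and put $y^+(\mu)=G_2(x^-,0)$. By assumption, $v$ has an isolated zero at $0$ and $\partial_x^2G_1\ne0$ at $(x^-,0)$. Also $\partial_xG_2\neq0$ there, since the transition is a local diffeomorphism.

The return map $g_\mu^{n+n_0}:(x,y)\mapsto(\bar x,\bar y)$ is given by
$$\xi_n(\bar x,\bar y)=\gamma^nG_1(x,\lambda^n\eta_n(x,y)),\qquad\bar y=G_2(x,\lambda^n\eta_n(x,y)).$$
Substitute $x=x^-+\gamma^{-n}X$ and $y=y^++\gamma^{-n}Y$, and likewise for $\bar x,\bar y$. Multiply both equations by $\gamma^n$ and expand, using $|\gamma\lambda|=1$ and $\partial_xG_1(x^-,0)=0$. On bounded sets we get
$$\bar Y=a_1X+a_2+O(\gamma^{-n}),\qquad
a_3\bar X=R_n(\mu)+a_4X^2+a_5X+a_6Y+a_7+O(\gamma^{-n}),$$
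where
$$R_n(\mu)=\gamma^{2n}G_1(x^-,\lambda^n\eta_n(x^-,y^+))-\gamma^n\xi_n(x^-,y^+)=\gamma^{2n}\big(v(\mu)+O(\gamma^{-n})\big).$$
The coefficients $a_i$ are uniformly bounded holomorphic functions of $\mu$, and $a_1,a_3,a_4$ are bounded away from zero.

Since $|b|=1$, we can choose a sequence $n\to\infty$ along which $b^{n+n_0}\to1$. Passing to a subsequence, we may assume that the $a_i$ converge. For $\mu\to0$ and $R_n(\mu)\to R$, the return maps then converge to a quadratic polynomial map. They multiply $\Omega_\mu$ by $b^{n+n_0}$. On bounded sets of $(X,Y)$, the ratio of the densities of $\Omega_\mu$ at any two points tends to $1$. So the limit map has Jacobian $1$. An affine change of coordinates, independent of $R$, brings it to the form $f_c$, where $c=c(R)$ is a non-constant affine function.

Put $c_n=c\circ R_n$. On any small circle about $\mu=0$, the function $R_n$ tends uniformly to infinity, and by Rouch\'e's theorem it has a zero inside the circle. Hence a component $\mathcal M_n$ of $c_n^{-1}(D_0)$ inside the circle is mapped properly onto $D_0$. On $\mathcal M_n$ we have $v(\mu)=O(\gamma^{-n})$, so these domains shrink to $0$. \qed

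\end{document}
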